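\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Hil}{\mathcal H}
\newcommand{\Lind}{\mathcal L}
\newcommand{\Dim}{\mathcal D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sk}{Sk}

\title{Kirby Colors as Heat Baths: Rapid Mixing and the Arrhenius Law for Non-Abelian Topological Order in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Kitaev's quantum double model of any finite group, weakly coupled to a thermal bath, obeys a modified logarithmic Sobolev inequality at every inverse temperature $\beta$, with a constant that is at least $e^{-c(1+\beta)}$ and independent of the system size. Every initial state on the $L\times L$ torus therefore thermalizes in time $e^{O(1+\beta)}\log L$, and the relaxation time follows an Arrhenius law. For non-abelian groups, the best earlier result known to us was a spectral gap bound that is doubly exponentially small in $\beta$. The theorem holds for the anyon net of any unitary modular category, which includes Hopf algebra quantum doubles and string-nets with tails. The proof describes local operators as skeins and uses the transparency of the Kirby color. Thermal resamplings of two regions compose exactly to the resampling of their union when the overlap is Kirby colored. A large overlap is approximately Kirby colored, which removes the dependence on the size. A single site can be made exactly Kirby colored at the price of a Boltzmann factor, which controls the dependence on the temperature.
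\end{abstract}

\section{Introduction}

\subsection{General motivation}

A topologically ordered medium stores quantum information in degrees of freedom that no local probe can read. At positive temperature, anyons appear and wander, and the stored information is eventually lost \cite{DKLP02}. How long this takes decides whether the medium can serve as a passive memory. It also decides how quickly its thermal state can be prepared.

In two dimensions the energy barrier against logical errors is bounded \cite{BT09,LCP13}. This does not bound the lifetime, since a process of low energy may be very unlikely. Entropic effects of this sort have been explored as a resource \cite{BAP14,BLPSW16}, and non-abelian anyons are natural candidates: they carry a nonlocal fusion space, and two of them need not annihilate when they meet. One would like to know whether a non-abelian model can take more than logarithmic time in its size to thermalize, and whether its relaxation time can grow faster than the Arrhenius form $e^{O(\beta)}$.

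\subsection{Abelian and non-abelian models}

The abelian case is well understood. Alicki, Fannes and Horodecki \cite{AFH09} bounded the spectral gap of the Davies generator of the toric code by $e^{-O(\beta)}$, uniformly in the size. K\'om\'ar, Landon-Cardinal and Temme \cite{KLT16} proved an Arrhenius bound for abelian quantum doubles. A gap gives a mixing time polynomial in the size. Logarithmic mixing follows from the stronger modified logarithmic Sobolev inequality (MLSI), which Stengele et al.\ \cite{Ste25} proved for CSS codes including the toric code.

For non-abelian groups, the closest result is due to Lucia, P\'erez-Garc\'ia and P\'erez-Hern\'andez \cite{LPP23}. Using tensor network methods, they obtained a size-independent gap at every temperature, with a lower bound that is doubly exponentially small in $\beta$. This leaves room both for polynomial mixing times and for super-Arrhenius protection. We know of no earlier MLSI at all temperatures, and no Arrhenius bound, for a non-abelian model.

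\subsection{Introduction to our results}

We exclude both possibilities. We work with \emph{anyon nets}, in which each lattice site holds an object of a unitary modular category and the energy is a sum of on-site terms. Kitaev's model \cite{Kit03}, on its full tensor product Hilbert space, is an example. Let $\sigma$ be the Gibbs state, $\rho_t$ the evolution of an arbitrary state under the bath, and $\gamma_0$ a lower bound on the rates of transitions that do not raise the energy. Our main result is
\begin{equation}\label{intro}
D(\rho_t\|\sigma)\le e^{-\alpha t}D(\rho_0\|\sigma),\qquad \alpha=\gamma_0\,e^{-c(1+\beta)},
\end{equation}
where $c$ depends neither on $\beta$ nor on the size. We also show that the gap of a large system is $O(e^{-\beta\Delta})$, where $\Delta$ is the energy of the lightest anyon. So the form of \eqref{intro} is optimal, although we do not determine the best $c$.

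The starting point is the method of Reisch \cite{Reisch}, which categorifies an argument of Kirillov \cite{Kir11}. There, lattice spaces are identified with skein spaces, and an obstacle carrying a Kirby color is shown to be transparent. Those works apply transparency to ground state projectors. We apply its 1-categorical form to thermal resampling maps. Composing the resamplings of two regions produces a sum over the anyons in their overlap. When the sum has Kirby weights the overlap disappears, and what remains is the resampling of the union.

The analytic framework is borrowed. The recursion over rectangles goes back to \cite{Ces01,DPP02}, and has quantum versions in \cite{KB16,KACR25,Ste25}. The passage from the completely positive order to entropy inequalities is due to \cite{GR22,GJLL25}. We also use a change of measure in the manner of \cite{HS87} and a comparison along paths in the manner of \cite{DSC93}. Relaxing a region by means of one mobile excitation is an idea familiar from kinetically constrained models \cite{CMRT08}. Our contribution is the three transparency lemmas of Section \ref{main}, which supply the input that these methods need.

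\subsection{Organization}

Section \ref{background} defines anyon nets and their baths, and collects the tools we use. Section \ref{main} proves the transparency lemmas, the main theorem and the upper bound on the gap. Section \ref{models} specializes to quantum doubles and string-nets.

\section{Background: anyon nets and their thermal baths}\label{background}

\subsection{Anyon nets}

Fix a nontrivial unitary modular category $\Z$. Its simple objects are $a,b,\dots$, with dimensions $d_a\ge1$, and $\Dim=\sum_ad_a^2$. Fix an object $X$ in which every simple object occurs, and an endomorphism $h$ of $X$ with $0\le h\le J$.

The \emph{sites} are the points of the $L\times L$ square lattice on the torus $T$. The Hilbert space $\Hil=V(T;X,\dots,X)$ is the Reshetikhin--Turaev space of $T$ with every site labeled by $X$. The Hamiltonian and the Gibbs state are
\begin{equation}
H=\sum_xh_x,\qquad \sigma=e^{-\beta H}/\tr e^{-\beta H},
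\end{equation}
where $h_x$ is $h$ acting at the site $x$.

A \emph{region} is a connected subsurface $F\subset T$ whose boundary is nonempty and avoids the sites. We write $|F|$ for the number of sites in $F$. Its local algebra $\A(F)$ is the skein module of the handlebody $F\times[0,1]$, with an $X$-labeled point at the top and at the bottom of each site. The product is stacking. We use the following standard properties of the unitary modular functor \cite{Tur94,BK01}.

\begin{itemize}
\item \textbf{Factorization.} Summing over labelings $\lambda$ of the boundary circles by simple objects,
\begin{equation}
\Hil=\bigoplus_\lambda V(F;\lambda)\otimes V(T\setminus F;\bar\lambda),\qquad
\A(F)\cong\bigoplus_\lambda\End V(F;\lambda).
\end{equation}
The algebra depends only on the isotopy class of $F$ relative to the sites. It grows with $F$, and disjoint regions commute. If $F$ is a disc, then $V(F;a)=\Hom(a,X^{\otimes|F|})$. If $T\setminus F$ is a disc without sites, then $\A(F)$ maps onto $\End\Hil$.
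\item \textbf{Inner product.} Up to an overall constant, the skein inner product on $\A(F)$ is $\sum_\lambda d_\lambda\tr(x_\lambda^\dagger y_\lambda)$. Here $d_\lambda$ is the product of the dimensions of the boundary labels.
\item \textbf{Gluing rule.} Let a handlebody $M$ be obtained by gluing handlebodies $M_1,M_2$ along $k$ discs. Joining one strand through each disc gives a map
\begin{equation}\label{gluing}
\bigoplus_{b_1,\dots,b_k}\Sk(M_1;b_1,\dots,b_k)\otimes\Sk(M_2;\bar b_1,\dots,\bar b_k)\longrightarrow\Sk(M),
\end{equation}
where the $b_i$ are simple. After each summand is multiplied by $\prod_i\sqrt{d_{b_i}}$, this map is a constant multiple of a unitary.
\end{itemize}

A \emph{rectangle} of sites is regarded as a disc around these sites. A \emph{bond} $e$ is a rectangle consisting of two neighboring sites.

\subsection{The bath}

At each site $x$ the bath couples to a finite set of Hermitian operators $S$. They lie in the algebra of the square of radius $r$ about $x$, and are chosen in a translation invariant way. We assume that the bath is \emph{locally complete}: for every bond $e$, the couplings of the sites within distance $r$ of $e$ generate an algebra containing $\A(e)$.

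Write $S=\sum_\nu S_\nu$, where $S_\nu$ lowers the energy by $\nu$. Since $H$ is on-site, $S_\nu$ lies in the same local algebra as $S$. The Davies generator \cite{Dav74} is $\Lind=\sum_x\Lind_x$, with
\begin{equation}
\Lind_x(f)=\sum_{S\text{ at }x}\sum_\nu\gamma(\nu)\Big(S_\nu^\dagger fS_\nu-\tfrac12\{S_\nu^\dagger S_\nu,f\}\Big).
\end{equation}
The rates obey $\gamma(-\nu)=e^{-\beta\nu}\gamma(\nu)$, and $\gamma(\nu)\ge\gamma_0>0$ for the finitely many $\nu\ge0$ that occur. Maps act on observables, and a lower star denotes the dual action on states. Each $\Lind_x$ is self-adjoint for $\langle f,g\rangle_\sigma=\tr(\sigma f^\dagger g)$, and
\begin{equation}\label{dirichlet}
-\langle f,\Lind_xf\rangle_\sigma=\tfrac12\sum_{S,\nu}\gamma(\nu)\,\|[S_\nu,f]\|_\sigma^2 .
\end{equation}

\textbf{Convention.} The letters $c,C$ denote positive constants depending only on $\Z,X,h$ and the couplings. The letter $K$ denotes a quantity of the form $e^{c(1+\beta)}$. All may change from line to line. We take $L\ge L_0$, where $L_0$ depends only on $r$ and is large enough that the local squares used below embed in $T$.

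\subsection{Twirls and relative entropy}

Let $\N\subset\End\Hil$ be a unital $*$-subalgebra of the image of some $\A(F)$, invariant under conjugation by $e^{itH}$. Decompose $\Hil=\bigoplus_\lambda V_\lambda\otimes W_\lambda$ so that $\N=\bigoplus_\lambda\End V_\lambda$. Invariance gives $\sigma=\bigoplus_\lambda w_\lambda\otimes v_\lambda$. Only the terms $h_x$ with $x\in F$ act nontrivially on $\N$, so any two eigenvalues of $w_\lambda$ have ratio at most $e^{\beta J|F|}$. With matrix units $e^\lambda_{ij}$, the \emph{twirl} over $\N$ is
\begin{equation}\label{twirl}
E_\N(f)=\sum_\lambda\frac1{\tr w_\lambda}\sum_{i,j}\big(w_\lambda^{1/2}e^\lambda_{ij}\big)^\dagger f\,\big(w_\lambda^{1/2}e^\lambda_{ij}\big).
\end{equation}
This is the $\sigma$-preserving conditional expectation onto the commutant $\N'$. It is also the orthogonal projection onto $\N'$ for $\langle\cdot,\cdot\rangle_\sigma$. Physically, $E_{\N*}$ resamples $\N$ from equilibrium.

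We put $D_\N(\rho)=D(\rho\|E_{\N*}\rho)$, where $D$ is the relative entropy, and we abbreviate $E_F,D_F$ when $\N=\A(F)$. For $\N=\End\Hil$ we write $E_T,D_T$, so that $D_T(\rho)=D(\rho\|\sigma)$. By continuity we may assume that $\rho$ has full rank. The chain rule
\[
D(\rho\|E_{\N*}\xi)=D_\N(\rho)+D(E_{\N*}\rho\|E_{\N*}\xi)
\]
and data processing show that $D_\N$ increases with $\N$, and that
\begin{equation}\label{chain}
D(\rho\|E_{\N_1*}\cdots E_{\N_k*}\rho)\le\sum_iD_{\N_i}(\rho).
\end{equation}

For maps, $\Phi\le\Psi$ means that $\Psi-\Phi$ is completely positive. We write $\Phi\approx_\epsilon\Psi$ when $e^{-\epsilon}\Psi\le\Phi\le e^{\epsilon}\Psi$. The next two lemmas are forms of results in \cite{GR22,GJLL25}. We include proofs of the versions we need.

\paragraph{Lemma A (from norm to order)}
\emph{Let $\N$ be as above, with $n=|F|\ge1$. Let $\Theta(f)=\sum_jx_j^\dagger fy_j$, with $x_j,y_j\in\N$, preserve Hermiticity and have operator norm at most $\delta$ for $\|\cdot\|_\sigma$. Then $-K^n\delta E_\N\le\Theta\le K^n\delta E_\N$.}

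\textbf{proof:} Choose matrix units that diagonalize the $w_\lambda$, and expand $\Theta(f)=\sum_{\mu,\mu'}\theta_{\mu\mu'}e_\mu^\dagger fe_{\mu'}$ in them. Apply $\Theta$ to $|i\rangle\langle k|\otimes y$, where $i,k$ are basis vectors of $V_\lambda,V_{\lambda'}$ and $0\ne y:W_{\lambda'}\to W_\lambda$. The result is
\[
\sum_{j,l}\theta_{(ij),(kl)}\,|j\rangle\langle l|\otimes y .
\]
So the coefficients are determined by $\Theta$, and they form a Hermitian matrix. Comparing norms gives $|\theta_{\mu\mu'}|\le e^{\beta Jn/2}\delta$. As $\dim\N\le C^n$, we get $\|\theta\|\le K^n\delta$. By \eqref{twirl}, the coefficient matrix of $E_\N$ is diagonal with entries at least $K^{-n}$. A positive coefficient matrix defines a completely positive map, which proves the claim. $\blacksquare$

\paragraph{Lemma B (from order to entropy)}
\emph{Let $\Phi$ be unital and completely positive, with $E_\N\Phi=E_\N$ and $(1-\epsilon)E_\N\le\Phi\le(1+\epsilon)E_\N$ for some $0<\epsilon\le1/10$. Then $D(\rho\|\Phi_*\rho)\ge(1-5\epsilon)D_\N(\rho)$.}

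\textbf{proof:} Let $|Y|^2_\xi=\int_0^\infty\tr\big(Y(\xi+s)^{-1}Y(\xi+s)^{-1}\big)ds$. We use two standard facts \cite{GR22}. First, $\xi\le u\xi'$ implies $|Y|^2_{\xi'}\le u|Y|^2_\xi$. Second, for states,
\begin{equation}\label{bkm}
D(\rho\|\xi)=\int_0^1(1-t)\,|\rho-\xi|^2_{t\rho+(1-t)\xi}\,dt .
\end{equation}

Put $\xi=E_{\N*}\rho$ and $\rho^t=t\rho+(1-t)\xi$. Write $\Phi=(1-\epsilon)E_\N+\epsilon\Psi$. Then $\Psi_*$ is a channel fixing $\xi$, and $\psi=\Psi_*\rho$ satisfies $\psi\le2\xi$. Let $\kappa=\int_0^1\frac{1-t}{1+t}dt=2\ln2-1$. The two facts and data processing give
\[
\kappa|\psi-\xi|_\xi^2\le D(\psi\|\xi)\le D(\rho\|\xi).
\]
Since $\rho^t\ge(1-t)\xi$, it follows that $\int_0^1(1-t)|\psi-\xi|^2_{\rho^t}dt\le D(\rho\|\xi)/\kappa$.

Now $\rho-\Phi_*\rho=(\rho-\xi)-\epsilon(\psi-\xi)$ and $t\rho+(1-t)\Phi_*\rho\le(1+\epsilon)\rho^t$. By \eqref{bkm} and the triangle inequality,
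\[
D(\rho\|\Phi_*\rho)\ge\frac{(1-\epsilon/\sqrt\kappa)^2}{1+\epsilon}D(\rho\|\xi)\ge(1-5\epsilon)D(\rho\|\xi).\qquad\blacksquare
\]

Finally, we quote a theorem of Gao and Rouz\'e \cite{GR22}. Let $\mathcal M$ be a Lindblad generator on a matrix algebra, self-adjoint for $\langle\cdot,\cdot\rangle_\sigma$. Let $E$ be the conditional expectation onto its kernel, $g$ its spectral gap, and suppose $\mathrm{id}\le uE$. Then
\begin{equation}\label{GR}
-\tr\big(\mathcal M_*\rho\,(\ln\rho-\ln\sigma)\big)\ge c_0\,\frac gu\,D(\rho\|E_*\rho),
\end{equation}
with a universal constant $c_0>0$. We will use this only on regions of bounded size.

\section{Thermalization from Kirby colors}\label{main}

\subsection{The color of a set of sites and the 1st transparency lemma}

It is convenient to allow a different weight at each site. A \emph{weight} is a positive invertible $w_x\in\End X$. Put $w_F=\prod_{x\in F}w_x$. A choice of weights defines a state proportional to $\prod_xw_x$, and twirls $E_F$ given by \eqref{twirl} with $w_\lambda$ the restriction of $w_F$ to $V(F;\lambda)$. The \emph{thermal} weight is $e^{-\beta h}$.

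The \emph{color} of a set $B$ of sites in a disc is the following element of the fusion ring:
\begin{equation}
n(B)=\sum_bn_b(B)\,b,\qquad n_b(B)=\text{the trace of $w_B$ on }\Hom(b,X^{\otimes|B|}).
\end{equation}
It is the product of the colors of the individual sites. The \emph{Kirby color} is $\omega=\sum_bd_b\,b$, and it satisfies $a\omega=d_a\omega$. We normalize colors to have dimension one, writing $\hat n=n/\sum_bn_bd_b$ and $\hat\omega=\omega/\Dim$, and we set
\begin{equation}
\eta(B)=\max_b\big|\ln\big(\hat n_b(B)/\hat\omega_b\big)\big| .
\end{equation}

Let $m_a\ge1$ be the multiplicity of $a$ in $X$. A site is \emph{hot} if its weight is $d_a/m_a$ on the $a$-isotypic part of $X$, for every $a$. A hot site has color exactly $\omega$.

\paragraph{Transparency lemma I}
\emph{If $B$ contains a hot site, then $\eta(B)=0$. If all sites of $B$ are thermal and $p=e^{-\beta J}/d_X$, then $\eta(B)\le2\Dim e^{-p|B|}$ whenever the right side is at most $1$.}

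\textbf{proof:} The first claim follows from $a\omega=d_a\omega$.

For a thermal site, every coefficient of the normalized color $\hat n$ is at least $p$, while $\hat\omega_b\le1$. So $\hat n=p\hat\omega+(1-p)\mu$, where $\mu$ has nonnegative coefficients and dimension one. Since $\mu\hat\omega=\hat\omega=\hat\omega^2$,
\[
\hat n^k=\hat\omega+(1-p)^k(\mu^k-\hat\omega).
\]
The coefficient of $b$ in $\mu^k$ lies between $0$ and $1/d_b$. Hence $|(\hat n^k)_b/\hat\omega_b-1|\le\Dim(1-p)^k$. Now use $|\ln(1+x)|\le2|x|$ for $|x|\le1/2$. $\blacksquare$

\subsection{Gluing twirls and the 2nd transparency lemma}

The normalizations $\tr w_\lambda$ in \eqref{twirl} are not local. We first replace them by topological ones. For an orthonormal basis $\{x_i\}$ of $\A(F)$, define
\begin{equation}
\Psi_F(f)=\sum_i\big(w_F^{1/2}x_i\big)^\dagger f\,\big(w_F^{1/2}x_i\big).
\end{equation}
This does not depend on the basis. Taking the basis $e^\lambda_{ij}/\sqrt{d_\lambda}$ shows that
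\begin{equation}\label{z}
\Psi_F(f)=z_FE_F(f),\qquad z_F=\Psi_F(1)=\sum_\lambda\frac{\tr w_\lambda}{d_\lambda}P_\lambda ,
\end{equation}
where $P_\lambda$ projects onto the boundary labeling $\lambda$.

Call $F$ \emph{$\epsilon$-flat} if $e^{-\epsilon}u\le z_F\le e^\epsilon u$ for some scalar $u>0$. Each map $f\mapsto P_\lambda E_F(f)$ is completely positive, so in that case $\Psi_F\approx_\epsilon uE_F$. For a disc we have $\tr w_a=n_a(F)$. A disc $F$ is therefore $\eta(F)$-flat.

\paragraph{Transparency lemma II}
\emph{Let $F_1,F_2$ be regions whose intersection is a disjoint union of discs $B_1,\dots,B_k$, and whose union $F$ is a region. Suppose that $F_j$ is $\epsilon_j$-flat, and put $\epsilon=\epsilon_1+\epsilon_2+\sum_i\eta(B_i)$. Then $F$ is $\epsilon$-flat, and}
\begin{equation}
E_{F_2}E_{F_1}\approx_{2\epsilon}E_F .
\end{equation}

\textbf{proof:} Let $\{x_i\}$ and $\{y_j\}$ be orthonormal bases of $\A(F_1)$ and $\A(F_2)$, and put $w_B=\prod_iw_{B_i}$. The weights of sites outside $F_1$ commute with $\A(F_1)$. So the Kraus operators of $\Psi_{F_2}\Psi_{F_1}$ are
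\[
w_{F_1}^{1/2}x_i\,w_{F_2}^{1/2}y_j=w_F^{1/2}\,m(x_i\otimes y_j),
\]
where $m:\A(F_1)\otimes\A(F_2)\to\A(F)$ is defined by $m(x\otimes y)=x\,w_B^{1/2}y$.

For a finite family of vectors $v_l\in\A(F)$, consider the map $f\mapsto\sum_l(w_F^{1/2}v_l)^\dagger f\,(w_F^{1/2}v_l)$. It depends only on the operator $\sum_l|v_l\rangle\langle v_l|$ on the Hilbert space $\A(F)$, and this dependence is linear and order preserving. The identity operator gives $\Psi_F$, and $mm^\dagger$ gives $\Psi_{F_2}\Psi_{F_1}$. It remains to diagonalize $mm^\dagger$.

The product $m(x\otimes y)$ places $F_1\times[1,2]$ on top of $F_2\times[0,1]$. These two handlebodies meet along the discs $B_i\times\{1\}$, and their union is a copy of $F\times[0,1]$. In each disc, fuse the strands into simple objects:
\[
X^{\otimes|B_i|}=\bigoplus_bU_{i,b}\otimes b,\qquad U_{i,b}=\Hom(b,X^{\otimes|B_i|}).
\]
Then $m$ acts in two steps. The first step kills the summands in which the labels from above and below disagree. On the others it contracts $U_{i,b_i}^*\otimes U_{i,b_i}$ through $w_{B_i}^{1/2}$, which is a linear functional of squared norm $n_{b_i}(B_i)$. The second step is the gluing map \eqref{gluing}. By the gluing rule, the eigenvalues of $mm^\dagger$ are a common constant times
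\begin{equation}
\prod_{i=1}^k\frac{n_{b_i}(B_i)}{d_{b_i}} .
\end{equation}
If every $B_i$ is Kirby colored, these numbers are all equal. In general, they lie within a factor $\exp\big(\pm\sum_i\eta(B_i)\big)$ of a constant.

Combining this with the flatness of $F_1$ and $F_2$ gives $\Psi_F\approx_\epsilon uE_{F_2}E_{F_1}$ for some $u>0$. Evaluating at the identity shows that $e^{-\epsilon}u\le z_F\le e^\epsilon u$. So $F$ is $\epsilon$-flat and $\Psi_F\approx_\epsilon uE_F$, and the last claim follows. $\blacksquare$

\medskip
\textbf{Remark: covering the torus.} Let $F_0$ be the $L\times L$ rectangle containing all the sites. Let $G_1$ be the rectangle that crosses the vertical cut of $F_0$ and consists of the first and last $\lfloor L/3\rfloor$ columns, with the first and last $\lfloor L/3\rfloor$ rows removed. Define $G_2$ in the same way with rows and columns exchanged. Each $G_j$ meets $F_0$ in two discs with at least $\lfloor L/3\rfloor^2$ sites each, and $G_1,G_2$ are disjoint. The complement of $F_0\cup G_1\cup G_2$ is a disc without sites. Two applications of the lemma give
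\begin{equation}\label{torus}
E_{G_2}E_{G_1}E_{F_0}\approx_{C\eta}E_T,
\end{equation}
where $\eta$ is the largest value of $\eta(\cdot)$ on the three rectangles and the four overlap discs.

\subsection{A single hot site and the 3rd transparency lemma}

At low temperature, the first lemma needs overlaps of about $e^{\beta J}$ sites. A bound on the relaxation of such a region that is exponential in its volume would be doubly exponential in $\beta$. We now prove a bound that is polynomial in the volume.

A \emph{block} is either a rectangle with at least two sites or the whole torus. In the statement below all weights are thermal.

\paragraph{Transparency lemma III}
\emph{For every block $R$ with $n$ sites and every operator $f$,}
\begin{equation}\label{poincare}
\|f-E_Rf\|_\sigma^2\le Kn^3\sum_{e\subset R}\|f-E_ef\|_\sigma^2 .
\end{equation}

\textbf{proof:} Write $\delta(F)=\|f-E_Ff\|_\sigma=\dist_\sigma(f,\A(F)')$. Let $\sigma^\circ$ be the state obtained by making at most four sites hot, and let $E^\circ_F$ and $\delta^\circ(F)$ be the corresponding twirls and distances. We have $K^{-1}\sigma\le\sigma^\circ\le K\sigma$, and the commutant $\A(F)'$ does not depend on the weights. Hence
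\begin{equation}\label{HS}
K^{-1}\delta(F)\le\delta^\circ(F)\le K\delta(F)\qquad\text{for every }F.
\end{equation}
We will also use that, for contractions $Q_i$,
\begin{equation}\label{telescope}
\|f-Q_k\cdots Q_1f\|\le\sum_i\|f-Q_if\| .
\end{equation}

First let $R$ be a rectangle. Number its sites $0,\dots,n-1$ along a snake path, and let $e_k$ be the bond from $k-1$ to $k$. Make site $0$ hot. Let $R_k$ be a thin disc around the path from $0$ to $k$. Let $C_k$ be a thin disc containing only the sites $0$ and $k$, running alongside the path. Then $R_{k-1}\cap C_k$ is a small disc around site $0$, and $R_{k-1}\cup C_k$ is isotopic to $R_k$.

All these discs contain the hot site. The first two transparency lemmas therefore apply with $\epsilon=0$, and give $E^\circ_{R_k}=E^\circ_{C_k}E^\circ_{R_{k-1}}$. Since $R_1=C_1$ and $R_{n-1}$ is isotopic to $R$, we obtain the exact identity
\begin{equation}
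E_R^\circ=E^\circ_{C_{n-1}}\cdots E^\circ_{C_1}.
\end{equation}
In words, one hot site resamples the whole rectangle by visiting the other sites one at a time. By \eqref{telescope} and \eqref{HS},
\begin{equation}\label{star}
\delta(R)\le K\sum_k\delta(C_k).
\end{equation}

We now return to the thermal weights and compare $C_k$ with bonds. Let $u_j\in\A(e_j)$ be the braiding that exchanges the two sites of $e_j$. We take all of these with the same handedness, so that they carry the disc $e_k$ to $C_k$:
\[
\A(C_k)=u\,\A(e_k)\,u^\dagger,\qquad u=u_1\cdots u_{k-1}.
\]
By naturality of the braiding, $u_j$ commutes with $H$. So conjugation by $u_j$ is an isometry for $\|\cdot\|_\sigma$. It fixes $\A(e_j)'$ pointwise, which gives $\|u_j^\dagger fu_j-f\|_\sigma\le2\delta(e_j)$. Thus
\[
\delta(C_k)=\dist_\sigma\big(u^\dagger fu,\A(e_k)'\big)\le\delta(e_k)+\|u^\dagger fu-f\|_\sigma\le2\sum_{j\le k}\delta(e_j).
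\]
With \eqref{star} this gives $\delta(R)\le Kn\sum_j\delta(e_j)$, and Cauchy--Schwarz gives \eqref{poincare}.

For the torus, make one site hot in each of the four overlap discs in \eqref{torus}. That relation then holds with $\eta=0$. By \eqref{telescope} and \eqref{HS},
\[
\delta(T)\le K\big(\delta(F_0)+\delta(G_1)+\delta(G_2)\big),
\]
and the case of rectangles finishes the proof. $\blacksquare$

\subsection{From bonds to the whole lattice}

From now on all weights are thermal. The three lemmas combine into a statement that makes no reference to the bath.

\paragraph{Proposition 1 (approximate tensorization)}
\emph{For every state $\rho$,}
\begin{equation}\label{AT}
D(\rho\|\sigma)\le K\sum_eD_e(\rho),
\end{equation}
\emph{where the sum runs over all bonds.}

\textbf{proof:} For a block $R$, let $A(R)$ be the least constant such that $D_R\le A(R)\sum_{e\subset R}D_e$ on all states. We bound $A(T)$ in three steps.

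\emph{Step 1: a polynomial bound.} Let $R$ have $n$ sites and $N\le2n$ bonds, and put $\Phi=N^{-1}\sum_{e\subset R}E_e$. For $\langle\cdot,\cdot\rangle_\sigma$ this is a positive contraction, and $\Phi E_R=E_R\Phi=E_R$. By \eqref{poincare},
\[
\|\Phi^k-E_R\|\le e^{-k/(Kn^4)}.
\]
The Kraus operators of $\Phi^k$ and $E_R$ lie in the algebra of $R$. By Lemma A, there is $k\le Kn^5$ with $\frac9{10}E_R\le\Phi^k\le\frac{11}{10}E_R$.

The map $\Phi^k$ is the average of all products of $k$ bond twirls. Lemma B, convexity of $D$ in its second argument, and \eqref{chain} give
\[
D_R(\rho)\le2D(\rho\|\Phi_*^k\rho)\le\frac{2k}N\sum_{e\subset R}D_e(\rho).
\]
Hence $A(R)\le Kn^5$ for every block.

\emph{Step 2: rectangles.} Put $\ell=C_1/p^2$, with $p$ as in the first transparency lemma and $C_1$ a large constant. Then $\ell\le K$. By Step 1, $A(R)\le K$ whenever both sides of $R$ are at most $\ell$.

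Suppose that $R$ has $a>\ell$ columns; rows are treated in the same way. The middle third of $R$ contains $s\ge\sqrt a/5$ disjoint strips $B_1,\dots,B_s$, each of $\lfloor\sqrt a\rfloor$ columns. For each $i$, write $R=R_i^-\cup R_i^+$ as a union of two rectangles with intersection $B_i$. Both have at most $3a/4$ columns.

The first two transparency lemmas give $E_{R_i^+}E_{R_i^-}\approx_\epsilon E_R$ with $\epsilon\le Ce^{-p\sqrt a}$. This is small, because $p\sqrt a\ge\sqrt{C_1}$. By Lemma B and \eqref{chain},
\[
D_R\le\big(1+Ce^{-p\sqrt a}\big)\big(D_{R_i^-}+D_{R_i^+}\big).
\]
A bond lies in both $R_i^-$ and $R_i^+$ only if it lies in $B_i$, and this happens for at most one $i$. Averaging over $i$ gives
\begin{equation}
A(R)\le\big(1+Ce^{-p\sqrt a}\big)\Big(1+\frac5{\sqrt a}\Big)\max_{i,\pm}A(R_i^\pm).
\end{equation}

Iterate until both sides are at most $\ell$. Along any branch of the iteration, list the lengths at which a given side is cut, from last to first. The $j$th of these is at least $\ell(4/3)^{j-1}$. The product of all the prefactors is therefore bounded by a constant independent of $\beta$. So $A(R)\le K$ for every rectangle.

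\emph{Step 3: the torus.} If $L\le\ell$, Step 1 gives $A(T)\le K$. Otherwise, the first transparency lemma makes the error in \eqref{torus} small enough for Lemma B. Together with \eqref{chain}, this gives $D_T\le2(D_{F_0}+D_{G_1}+D_{G_2})$, and Step 2 applies. $\blacksquare$

\subsection{The main theorem}

\paragraph{Theorem}
\emph{Consider an anyon net coupled to a locally complete bath. There is a constant $c$ such that, for all $\beta\ge0$, all $L\ge L_0$ and all states $\rho$,}
\begin{equation}\label{MLSI}
D(e^{t\Lind_*}\rho\,\|\,\sigma)\le e^{-\alpha t}D(\rho\|\sigma),\qquad\alpha=\gamma_0\,e^{-c(1+\beta)}.
\end{equation}
\emph{In particular, the spectral gap of $\Lind$ is at least $\alpha/2$, and $\|e^{t\Lind_*}\rho-\sigma\|_1\le\varepsilon$ as soon as}
\begin{equation}\label{mixing}
t\ge\frac{e^{c(1+\beta)}}{\gamma_0}\,\ln\frac{C(1+\beta)L^2}{\varepsilon^2}.
\end{equation}

\textbf{proof:} Fix a bond $e$. Let $\Lind_e$ be the sum of the $\Lind_x$ over the sites within distance $r$ of $e$, and let $\N$ be the algebra generated by its jump operators $S_\nu$. This algebra is invariant under conjugation by $e^{itH}$. It contains $\A(e)$ by local completeness, and it lies in $\A(Q)$ for a square $Q$ of bounded size. By \eqref{dirichlet}, the kernel of $\Lind_e$ is $\N'$.

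We first bound the gap of $\Lind_e$. Let $\tilde\sigma$ be the Gibbs state with the terms $h_x$, $x\in Q$, removed. Then $K^{-1}\sigma\le\tilde\sigma\le K\sigma$, and $\tilde\sigma$ commutes with $\A(Q)$. Left and right multiplication thus give a $*$-representation of $\A(Q)\otimes\A(Q)^{\rm op}$ on $\End\Hil$, with respect to $\langle\cdot,\cdot\rangle_{\tilde\sigma}$.

The quadratic form $\sum_{S,\nu}\|[S_\nu,f]\|^2_{\tilde\sigma}$ is represented by a positive element of this finite-dimensional algebra. That element depends neither on $\beta$ nor on $L$. Its least nonzero eigenvalue is therefore a constant, and
\[
\sum_{S,\nu}\|[S_\nu,f]\|^2_{\tilde\sigma}\ge c\,\dist_{\tilde\sigma}(f,\N')^2 .
\]
Every rate is at least $\gamma_0/K$. Changing back to $\sigma$ and using \eqref{dirichlet}, we find that the gap of $\Lind_e$ is at least $\gamma_0/K$.

Lemma A, applied to the identity map, gives $\mathrm{id}\le KE_\N$. So \eqref{GR} yields
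\[
-\tr\big(\Lind_{e*}\rho\,(\ln\rho-\ln\sigma)\big)\ge\frac{\gamma_0}K\,D_\N(\rho)\ge\frac{\gamma_0}K\,D_e(\rho).
\]
Each $\Lind_x$ occurs in the same bounded number of the $\Lind_e$. Summing over bonds and using Proposition 1 gives
\[
-\tr\big(\Lind_*\rho\,(\ln\rho-\ln\sigma)\big)\ge\frac{\gamma_0}K\,D(\rho\|\sigma).
\]
The left side is the rate of decrease of $D(\cdot\|\sigma)$ along the semigroup, so \eqref{MLSI} follows.

The gap bound is the standard linearization of \eqref{MLSI} at $\sigma$. Finally, $\dim\Hil\le C^{L^2}$ and $0\le H\le JL^2$ imply $D(\rho\|\sigma)\le C(1+\beta)L^2$. Pinsker's inequality then gives \eqref{mixing}. $\blacksquare$

\medskip
After the time \eqref{mixing}, any two initial states are within $2\varepsilon$ of each other. No decoder can then recover what was stored.

\subsection{The Arrhenius form is optimal}

Suppose that $h$ has the eigenvalue $0$ on the unit-isotypic part of $X$, and that its least eigenvalue on the remaining part is $\Delta>0$. Suppose also that $\gamma(\nu)\le\gamma_1$ for $\nu\ge0$.

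\paragraph{Proposition 2}
\emph{For each $\beta$ and all sufficiently large $L$, the spectral gap of $\Lind$ is at most $C\gamma_1e^{-\beta\Delta}$.}

\textbf{proof:} Let $Q$ be a disc with a bounded number of sites. Gather the other sites into a disc $B$ disjoint from $Q$. In the state $\sigma$, the outside of $Q$ gives the total charge $a$ of $Q$ the weight $\sum_bn_b(B)\dim V(T;a,b)$. We have
\[
\sum_bd_b\dim V(T;a,b)=\Dim\, d_a .
\]
By the first transparency lemma, the weight of $a$ is thus proportional to $d_a$, up to an error exponentially small in $L^2$. Up to this error, $\sigma$ restricts on $\A(Q)$ to the product state $f\mapsto\tr_q(w_Qf)/\tr_q(w_Q)$, where $\tr_q$ is the quantum trace.

Let $q_x$ project onto the non-unit summands of $X$ at $x$, and let $N=\sum_xq_x$ count the anyons. Applying the above to discs with one or two sites shows that the variance of $N$ is at least $cL^2e^{-\beta\Delta}$ for large $L$.

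A jump operator supported in a square $Q$ preserves the total charge of $Q$. So it cannot connect a state with no anyon in $Q$ to a state with exactly one. If it changes $N$, then the initial or the final state has at least two anyons in $Q$, and hence energy at least $2\Delta$ there. By detailed balance, the rate of such a jump times the probability of its initial state is at most $C\gamma_1e^{-2\beta\Delta}$. By \eqref{dirichlet},
\[
-\langle N,\Lind N\rangle_\sigma\le C\gamma_1L^2e^{-2\beta\Delta}.
\]
The gap is at most the ratio of this quantity to the variance. $\blacksquare$

\medskip
Thus, for rates of order one, the relaxation time of a large anyon net lies between $e^{\beta\Delta}/C$ and $e^{c(1+\beta)}$.

\section{Lattice models}\label{models}

\subsection{Quantum doubles}

Kitaev's model \cite{Kit03} for a finite group $G$ has the space $\mathbb C[G]$ on each edge, and the Hamiltonian $-\sum_vA_v-\sum_pB_p$. Pair each vertex $v$ with the plaquette $p$ to its northeast, and call the pair a site. Each site carries an action of the Drinfeld double $D(G)$, and these actions commute.

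Balsam and Kirillov \cite{BK12} identify the multiplicity spaces of these actions with the spaces of the modular functor of $\Z=\mathrm{Rep}\,D(G)$. Applied to all sites at once, their theorem gives
\begin{equation}
\bigotimes_{\text{edges}}\mathbb C[G]\cong V(T;X,\dots,X),\qquad X=\bigoplus_a\mathbb C^{d_a}\otimes a .
\end{equation}
The operator $h=2-A_v-B_p$ belongs to $D(G)$, and so is an endomorphism of $X$. Up to an additive constant, Kitaev's Hamiltonian is therefore that of an anyon net, with $J=2$.

The two notions of locality agree up to a bounded distance. The algebra $\A(e)$ of a bond is generated by the operators of its two sites and the ribbon operators joining them \cite{Kit03,BMD08}. These act on nearby edges.

Conversely, let $Q$ be a square of sufficiently large but bounded size about a given edge. An operator on that edge commutes with all bond algebras outside $Q$. These generate $\A(T\setminus Q)$, because $T\setminus Q$ can be assembled from bonds by gluing along discs that contain sites, and the maps $m$ in the proof of the second transparency lemma are then onto. By factorization, the operator lies in $\A(T\setminus Q)'=\A(Q)$.

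It follows that single-edge couplings which generate the full matrix algebra of each edge form a locally complete bath.

\paragraph{Corollary}
\emph{Couple Kitaev's model of any finite group to a translation invariant Davies bath through operators that generate the algebra of each edge. Then \eqref{MLSI} and \eqref{mixing} hold at every temperature.}

\medskip
The identification in \cite{BK12} is proved for semisimple Hopf algebras. The corollary therefore also holds for the quantum double model of any finite-dimensional Hopf $C^*$-algebra.

\subsection{String-nets}

Let $\mathcal C$ be a unitary fusion category. Consider the Levin--Wen model \cite{LW05} with one tail in each plaquette, so that every anyon type can occur \cite{HGW18}, and impose the branching rules as constraints. Its Hilbert space is the string-net space of the torus with one marked puncture per plaquette.

By \cite{Kir11}, this space is $V(T;X,\dots,X)$ for the Drinfeld center $\Z=Z(\mathcal C)$. The object $X$ is induced from the sum of all simple objects of $\mathcal C$, so it contains every simple object of $\Z$. The plaquette term is the projector onto its unit summand. The theorem thus applies to every such model, including the doubled Fibonacci and doubled Ising models, for any locally complete bath that respects the branching rules.

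\medskip
\textbf{Remark: scope.} Our proof uses that the energy is on-site in the anyon description, and that it is the same at every site. For quantum doubles this covers the entire tensor product Hilbert space. For general string-nets it does not cover baths that violate the branching rules. Nor does it cover models with defect lines, such as that of \cite{BAP14}.

\end{document}
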